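\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ord}{{\mathcal O}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1]{\par\noindent{\sl Proof of #1}: }{\hfill$\Box$\par\medskip}
\numberwithin{equation}{section}

\title{Localization and Spectral Transition for Decaying Chirped Potentials beyond the Adiabatic Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the spectral type of the half-line discrete Schr\"odinger operator with potential
$\lambda n^{-\alpha}\cos(2\pi\omega n^\beta)$ for all $0<\alpha\le\frac12$, $\beta>1$ and $\lambda\ne0$,
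for almost every $\omega$ and almost every boundary condition.
The spectrum is pure point if $\alpha<\frac12$. If $\alpha=\frac12$, it is singular continuous for
$E^2<4-\frac{\lambda^2}{2}$ and pure point elsewhere.
The same holds for the explicit potential $\lambda n^{-\alpha}\cos(2\pi\sqrt2\,n^2)$.
Localization was known in the range $\alpha<1-\frac\beta2$, where the Landau-Zener crossings produced by the chirp
are adiabatic. In the non-adiabatic range we prove a first order formula for a product of transfer matrices
whose error does not depend on the number of crossings.
\end{abstract}

\section{Introduction and results}

The object of this paper is the difference equation
\begin{equation}\label{eq}
u(n+1)+u(n-1)+V(n)u(n)=Eu(n)\quad\text{for } n\ge1,
\end{equation}
with the decaying {\it chirped} potential
\begin{equation}\label{pot}
V(n)=\lambda n^{-\alpha}\cos\varphi(n),\qquad \varphi(n)=2\pi\omega n^\beta,
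\end{equation}
where $\lambda\neq0$ and $\omega$ are real, $\alpha>0$ and $\beta>1$.
For $\theta\in\R$, the boundary condition $u(0)=\theta u(1)$ defines a self-adjoint operator $H_\theta$
on $\ell^2(\{1,2,\dots\})$ with essential spectrum $[-2,2]$. We denote by $\rho_\theta$ the spectral measure
of the first basis vector and ask for its type.

The sequence $\cos\varphi(n)$ is a standard deterministic substitute for disorder \cite{GF}.
If it is replaced by bounded, centered, independent and identically distributed random variables, the answer is classical
\cite{Si82,DSS,KLS}: the spectrum is pure point for $\alpha<\frac12$ and absolutely continuous in $(-2,2)$ for $\alpha>\frac12$,
and at $\alpha=\frac12$ there is a transition between pure point and singular continuous spectrum.

For \eqref{pot} only a part of this picture has been established.
If $\alpha>\frac12$, the absolutely continuous spectrum has essential support $[-2,2]$ by general theorems \cite{CK,DK},
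and Frank and Larson \cite{FL23} excluded embedded singular spectrum for $1<\beta<2\alpha$.
The condition $\beta>1$ is necessary for localization, since for $\beta\le1$ absolutely continuous spectrum survives
for every $\alpha>0$ \cite{St,Lu}. The result closest to ours is due to Kr\"uger \cite{Kr}.
For $\lambda=\omega=1$ he proved pure point spectrum for almost every boundary condition when
\begin{equation}\label{kr}
1<\beta<2,\qquad 0<\alpha<1-\tfrac\beta2 .
\end{equation}
To our knowledge, there was no $\beta>1$ for which localization was known up to the threshold $\alpha=\frac12$,
or for which the transition at the threshold was known.

The range \eqref{kr} has a simple meaning. Write $E=2\cos k$. The potential couples the plane waves $e^{\pm ikn}$
resonantly where $\varphi'(n)\pm2k\in2\pi\Z$, and for $1<\beta<2$ each such point is a Landau-Zener crossing.
Near the site $N$ the interaction is of order $\e=N^{-\alpha}$ and the sweep rate is of order $h=N^{\beta-2}$,
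so the Landau-Zener parameter is
$$
\mu=\frac{\e^2}{h}=N^{2-\beta-2\alpha}.
$$
Thus \eqref{kr} is the adiabatic regime $\mu\to\infty$, in which one crossing is already an opaque barrier.
For $\alpha>1-\frac\beta2$ we are in the non-adiabatic regime $\mu\to0$. Each crossing is then almost transparent,
and localization can only come from the interference of many of them.
(For $\beta\ge2$ we have $\mu\to0$ for every $\alpha>0$, and the crossings are no longer separated.)

Watanabe and Zerzeri \cite{WZ} analyzed the regime $\mu\to0$ for a two-level system with a fixed number of crossings.
They multiply the local transfer matrices and keep the terms with at most one small entry.
The probability of leaving the unperturbed level is then the squared modulus of a sum of one amplitude per crossing,
that is, a diagonal part plus interference terms. We take this scheme from \cite{WZ}, though not the microlocal reduction
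used there. In our problem about $\mu^{-1}$ crossings are needed for a visible effect,
so the error has to be controlled independently of their number.
Infinite chains of crossings also occur in the work of Perelman \cite{Pe} and Frank and Larson \cite{FL22}
on Stark operators.

\medskip
We now list the properties of $V$ used in the non-adiabatic regime. Let $V$ be a real sequence depending measurably
on a point of a probability space $\Omega$, which may be a single point, and let $\E$ be the expectation.
Intervals of sites consist of integers. For $N=2^j$ put $D_j=(N,2N]$, and for an interval $I\subset D_j$ define
its {\it mass} and its correlations by
\begin{gather*}
m(I)=|I|N^{-2\alpha},\qquad C_I(0)=\sum_{n\in I}\big(V(n)^2-\sigma^2n^{-2\alpha}\big),\\
C_I(t)=\sum_{n,\,n+t\in I}V(n)V(n+t)\quad(t\ge1).
\end{gather*}
We assume that there are $\sigma,C>0$ and $\nu\in(0,1]$ such that the following hold for all $j$ and all $I\subset D_j$.
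\begin{enumerate}
\item[(H1)] $|V(n)|\le Cn^{-\alpha}$ for all $n$, everywhere on $\Omega$.
\item[(H2)] $\E\,\big|\sum_{n\in I}V(n)\big|^2\le C\,m(I)$.
\item[(H3)] $\E\sum_{0\le t\le \ell}C_I(t)^2\le C\,m(I)\big(\ell N^{-2\alpha}+N^{-\nu}\big)$ for all $\ell\ge1$.
\end{enumerate}
For a real solution $u$ of \eqref{eq} and $E\in(-2,2)$ we set
$$
U(n)=\big(u(n)^2+u(n+1)^2\big)^{\frac12},\qquad \gamma=\gamma(E)=\frac{\sigma^2}{2(4-E^2)}.
$$

\begin{theorem}[Non-adiabatic regime]\label{main}
Let $0<\alpha\le\frac12$. The potential \eqref{pot} has the properties below, with $\sigma^2=\frac{\lambda^2}2$,
\begin{itemize}
\item for almost every $\omega$, if $\beta>1$ and $\alpha>1-\frac\beta2$;
\item for every irrational $\omega$ with bounded partial quotients, if $\beta=2$.
\end{itemize}
More generally, any $V$ satisfying {\rm (H1)--(H3)} has them almost surely.
\begin{enumerate}
\item[\rm(i)] For every $\theta$, the operator $H_\theta$ has no absolutely continuous spectrum.
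\item[\rm(ii)] Let $\alpha<\frac12$. For almost every $E\in(-2,2)$ there is a solution with
\begin{equation}\label{rate}
-\log U(n)=n^{1-2\alpha+o(1)},\qquad
\lim_{J\to\infty}\frac1J\sum_{j=1}^J\frac{-\log U(2^j)}{2^{(1-2\alpha)j}}=\frac{\gamma(E)}{1-2\alpha}.
\end{equation}
For almost every $\theta$, the spectrum of $H_\theta$ is pure point and the eigenfunctions with $|E|<2$ satisfy \eqref{rate}.
\item[\rm(iii)] Let $\alpha=\frac12$. For almost every $E\in(-2,2)$ there is a solution with $U(n)=n^{-\gamma(E)+o(1)}$.
For almost every $\theta$, the measure $\rho_\theta$ is pure point on $\{E^2>4-\sigma^2\}$ and singular continuous on
$\{E^2<4-\sigma^2\}$. At $\rho_\theta$-almost every $E$ in the latter set,
$$
\liminf_{x\to0^+}\frac{\log\rho_\theta((E-x,E+x))}{\log x}=1-2\gamma(E).
$$
\end{enumerate}
\end{theorem}

\begin{remark}\leavevmode
\begin{description}
\item[(A) Comparison with disorder:] The exponent $\gamma$, the transition energy and the local dimension are those found
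in {\rm\cite{KLS}} for independent variables of variance $\sigma^2n^{-2\alpha}$.
\item[(B) Boundary conditions:] Pure point spectrum cannot hold for all $\theta$, since a dense $G_\delta$ set of $\theta$
gives no eigenvalue in $(-2,2)$ {\rm\cite{DMS,Go}}. We do not decide whether a prescribed $\theta$ is exceptional.
\item[(C) Frequencies and rates:] For integer $\beta$ and rational $\omega$ the sequence $\cos\varphi(n)$ is periodic,
so some $\omega$ must be excluded. For non-integer $\beta$ we do not know whether any $\omega\neq0$ is exceptional.
Nor do we claim that the mean in \eqref{rate} can be replaced by a limit.
\end{description}
\end{remark}

The second theorem covers the remaining exponents. In the range \eqref{kr} it is essentially the result of \cite{Kr}.
It also includes the line $\alpha=1-\frac\beta2$, on which $\mu$ stays of order one.

\begin{theorem}[Adiabatic and critical regimes]\label{adia}
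Let $V$ be given by \eqref{pot} with $1<\beta<2$, $0<\alpha\le1-\frac\beta2$ and $\omega\ne0$.
For almost every $E\in(-2,2)$ there is a non-zero solution decaying faster than any power of $n$.
No $H_\theta$ has absolutely continuous spectrum, and $H_\theta$ has pure point spectrum for almost every $\theta$.
\end{theorem}

Together with \cite{DK} and spectral averaging, the two theorems give the spectral type for all $\alpha>0$ and $\beta>1$,
for almost every $(\omega,\theta)$.

\medskip\noindent
{\it Outline of the proof of Theorem \ref{main}}:
We cut $D_j$ into blocks of small mass. On a block, the off-diagonal entry of the transfer matrix is close
to its first order term outside a small set of parameters. This is shown by repeatedly halving the block while
keeping the second order terms, as in rough path theory \cite{Ly} (compare the dyadic decompositions of \cite{CK}).
A local version of the trace formula of \cite{DK} shows that the exceptional set contributes little.
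When the blocks are multiplied, the diagonal parts add up to $\gamma$. The interference terms coming from $D_j$
oscillate in $k$ at the scale $2^{-2\alpha j}$. Hence they are almost orthogonal for distant $j$, and a law of large numbers removes them.
Only four moments of exponential sums are used. (For Weyl sums in the problem without decay, see \cite{HLS}.)

\smallskip\noindent
{\it Plan of the paper.} Section \ref{pre} contains estimates valid for any bounded potential.
Sections \ref{s3} and \ref{s4} prove the two theorems. The appendices contain the spectral theory that we quote,
the verification of (H1)--(H3), the law of large numbers and an algebraic lemma.

\section{Preliminaries}\label{pre}

Throughout, $K$ is an arbitrary compact subinterval of $(0,\pi)$, $K'$ is a slightly larger one, and
${\mathcal R}=\{k\,;\ \re k\in K,\ 0\le\im k\le1\}$. We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on $K$
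and on the fixed parameters, and $X\asymp Y$ for two-sided bounds. In almost everywhere statements the constants may also depend on the point.
In this section $V$ is any bounded real sequence.

\subsection{{\sl Transfer matrices in the frame of plane waves}}

Put $z=e^{ik}$, $E=z+z^{-1}$, $\tau=(2\sin k)^{-1}$ and $v_n=i\tau V(n)$. To a solution $u$ we associate
$$
p_n=z^n\big(u(n+1)-zu(n)\big),\qquad q_n=z^{-n}\big(u(n+1)-z^{-1}u(n)\big).
$$
Since $u(n)=i\tau(z^{-n}p_{n-1}-z^nq_{n-1})$, equation \eqref{eq} becomes
\begin{equation}\label{sys}
\begin{pmatrix}p_n\\ q_n\end{pmatrix}
=\begin{pmatrix}1-v_n&v_nz^{2n}\\-v_nz^{-2n}&1+v_n\end{pmatrix}
\begin{pmatrix}p_{n-1}\\ q_{n-1}\end{pmatrix}.
\end{equation}
For $I=(n_0,n_1]$ let $T_I=\left(\begin{smallmatrix}a_I&b_I\\c_I&d_I\end{smallmatrix}\right)$ be the matrix taking
$(p_{n_0},q_{n_0})$ to $(p_{n_1},q_{n_1})$. We abbreviate $a_n=a_{(0,n]}$ and $b_n=b_{(0,n]}$. For real $k$,
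$$
c_I=\overline{b_I},\quad d_I=\overline{a_I},\quad |a_I|^2=1+|b_I|^2,\quad \|T_I^{\pm1}\|=|a_I|+|b_I|.
$$
In that case the real solutions are those with $q_n=\overline{p_n}$, and they satisfy $|p_n|\asymp U(n)$.

Let $\zeta_n=z^{2n}q_{n-1}/p_{n-1}$. If $\zeta_n$ is bounded and $v_n$ is small, \eqref{sys} gives
\begin{equation}\label{ric}
\frac{p_n}{p_{n-1}}=1-v_n(1-\zeta_n),\qquad
\zeta_{n+1}=z^2\big(\zeta_n-v_n(1-\zeta_n)^2\big)+\Ord(|v_n|^2).
\end{equation}
The terms of first and second order in $T_I$ involve the following sums, in which $n,n'\in I$:
\begin{gather*}
P_I=\sum_n V(n),\qquad S_I=\sum_nV(n)z^{2n},\qquad M_I=\sum_{n'<n}V(n)V(n')(z^{2n'}-z^{2n}),\\
A_I=\frac12\sum_nV(n)^2+\sum_{n'<n}V(n)V(n')z^{2(n-n')}.
\end{gather*}
For real $k$ we have $2\re A_I=|S_I|^2$.

\subsection{{\sl Reflection coefficients at complex energies}}

For $I=(n_0,n_1]$ put $r_I=z^{2n_1}c_I/a_I$ and $s_I=z^{-2n_0}b_I/a_I$. If $I''$ follows $I'$ immediately, then
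\begin{equation}\label{comp}
a_{I'\cup I''}=a_{I'}a_{I''}(1+r_{I'}s_{I''}).
\end{equation}

\begin{lemma}\label{refl}
The function $a_I$ has no zero in $\mathcal R$. The functions $r_I,s_I$ are rational in $z$ of degree $\Ord(1+|I|)$,
bounded on $\mathcal R$ uniformly in $I$, and of modulus less than $1$ on $K$.
If $I_1$ is an initial segment of $I$, $k\in\mathcal R$ and $\eta=\im k>0$, then
\begin{equation}\label{loc}
|s_I-s_{I_1}|\lesssim\eta^{-3}e^{-c\eta|I_1|}.
\end{equation}
\end{lemma}

\begin{pf}{Lemma \ref{refl}}
On $\mathcal R$ we have $\im E\le0$, $\im z\ge c$ and $\im z^{-1}\le-c$.
The ratios $w_n=u(n+1)/u(n)$ satisfy $w_n=E-V(n)-1/w_{n-1}$. This recursion preserves the open lower half-plane,
and its inverse preserves the open upper half-plane. Let $w_-$ be the value at $n_1$ obtained from $w_{n_0}=z^{-1}$,
that is, from $q_{n_0}=0$. Let $w_+$ be the value at $n_0$ obtained from $w_{n_1}=z$, that is, from $p_{n_1}=0$.
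Then $\im w_-<0<\im w_+$. In particular $w_-\neq z$, so $a_I\ne0$, and
\begin{equation}\label{weyl}
r_I=\frac{w_--z^{-1}}{w_--z},\qquad s_I=-\frac{w_+-z}{w_+-z^{-1}}.
\end{equation}
This gives the degrees and the uniform bounds, and shows that $s_I$ is Lipschitz in $w_+$.
On $K$ we have $|r_I|^2=|s_I|^2=1-|a_I|^{-2}$.

For $\eta>0$, $w_+$ is the first diagonal entry of $(E-H)^{-1}$, where $H$ is the operator on $\ell^2((n_0,\infty))$ with
potential $V1_I$. Since $|\im E|\gtrsim\eta$, the Combes-Thomas estimate \cite{AW} bounds the $(n,n')$ entry of such a resolvent by
$C\eta^{-1}e^{-c\eta|n-n'|}$. The resolvent identity now gives \eqref{loc}.
\end{pf}

\subsection{{\sl A local trace formula}}

\begin{lemma}\label{trace}
Let $|V|\le\e$ on $I$, with $\e$ small enough. For real $g\in C^3(\R)$ supported in $K$,
$$
\Big|\int g(k)\big(\log|a_I|^2-\tau^2|S_I|^2\big)\,dk\Big|\lesssim \e^3|I|\,\|g\|_{C^3}.
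$$
\end{lemma}

\begin{pf}{Lemma \ref{trace}}
Take the solution with $(p,q)=(1,0)$ at the left end of $I$. Its $\zeta_n$ are bounded on $\mathcal R$ by Lemma \ref{refl}.
Let $\eta=\im k>0$, so that $|z|^2=e^{-2\eta}$. By \eqref{ric}, $\zeta_{n+1}=z^2\zeta_n+\Ord(\e)$, hence $\zeta_n=\Ord(\e/\eta)$.
Using \eqref{ric} again, we get $\zeta_{n+1}=z^2(\zeta_n-v_n)+\Ord(\e^2/\eta)$, and so
$$
\zeta_n=-\sum_{n'\in I,\ n'<n}v_{n'}z^{2(n-n')}+\Ord(\e^2\eta^{-2}).
$$
We insert this in $\log a_I=\sum_{n\in I}\log(1-v_n(1-\zeta_n))$ and obtain
$$
F:=\log a_I+i\tau P_I-\tau^2A_I=\Ord(\e^3|I|\eta^{-2}).
$$
The function $F$ is holomorphic near $\mathcal R$, and $2\re F=\log|a_I|^2-\tau^2|S_I|^2$ on $K$.
Extend $g$ by $\tilde g(k+i\eta)=\chi(\eta)\big(g+i\eta g'-\frac{\eta^2}2g''\big)(k)$, where $\chi$ is smooth,
equal to $1$ near $0$ and to $0$ near $1$. Then $|\bar\partial\tilde g|\lesssim\eta^2\|g\|_{C^3}$, and Stokes' formula gives
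$|\int gF\,dk|\le2\iint_{\mathcal R}|F\,\bar\partial\tilde g|$.
\end{pf}

Applying the lemma on $K'$ with $g\ge1_K$, and using Parseval's identity, we get
\begin{equation}\label{sL2}
\int_K|s_I|^2\,dk\le\int_K\log|a_I|^2\,dk\lesssim\e^2|I|.
\end{equation}

\subsection{{\sl Almost additivity and decaying solutions}}

The next lemma says that two adjacent barriers rarely cancel. Bounds of this kind are familiar from localization
by high barriers \cite{KMP} and from the fractional moment method \cite{AW}.

\begin{lemma}\label{nocancel}
If $I''$ follows $I'$ immediately and $x>0$, then
$$
\big|\{k\in K\,;\ |a_{I'\cup I''}|\le x|a_{I'}||a_{I''}|\}\big|\lesssim x.
$$
Consequently, for almost every $k$, all large $n_2$ and all $0\le n_0\le n_1\le n_2$,
\begin{equation}\label{add}
\big|\log|a_{(n_0,n_2]}|-\log|a_{(n_0,n_1]}|-\log|a_{(n_1,n_2]}|\big|\le4\log n_2 .
\end{equation}
\end{lemma}

\begin{pf}{Lemma \ref{nocancel}}
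Take $w_-$ for $I'$ and $w_+$ for $I''$. By \eqref{weyl},
$$
\frac1{1+r_{I'}s_{I''}}=\frac{(w_--z)(w_+-z^{-1})}{(z-z^{-1})(w_--w_+)}.
$$
This is a linear combination, with bounded coefficients, of $1$ and of
$$
\frac1{w_--w_+},\qquad\frac{w_+}{w_--w_+},\qquad\frac{w_-w_+}{w_--w_+}.
$$
Let $n$ be the right end of $I'$. These three functions are the entries $(n,n)$, $(n,n+1)$ and $(n+1,n+1)$ of
$(E-i0-H)^{-1}$, where $H$ is the operator on $\ell^2(\Z)$ with potential $V1_{I'\cup I''}$.
They are therefore boundary values of Cauchy transforms of measures of total variation at most $1$.
By Kolmogorov's weak type inequality, each exceeds $y$ in modulus on a set of measure $\Ord(1/y)$.
With \eqref{comp} this proves the first claim. For the second, take $x=n_2^{-4}$, apply the Borel-Cantelli lemma,
and note that $|1+r_{I'}s_{I''}|\le2$.
\end{pf}

\begin{lemma}\label{decay}
Let $k\in K$ and assume one of the following:
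\begin{enumerate}
\item[\rm(a)] \eqref{add} holds and $\log|a_n|/\log n\to\infty$;
\item[\rm(b)] $|a_n|=n^{\gamma+o(1)}$ with $\gamma>0$, and $\max_{I\subset D_j}\|T_I\|=2^{o(j)}$.
\end{enumerate}
Then there is a real solution with $U(n)=|a_n|^{-1+o(1)}$, and every real solution independent of it has $U(n)\asymp|a_n|$.
\end{lemma}

\begin{pf}{Lemma \ref{decay}}
Put $s_n=b_n/a_n$. Matrix multiplication gives
$$
s_{n'}-s_n=\frac{b_{(n,n']}}{a_na_{n'}}\qquad(n<n').
$$
In case (a) we sum over single sites. We have $|a_{n'-1}|\asymp|a_{n'}|$, and $|a_{n'}|\ge n'^{-4}|a_n|$ for large $n'>n$ by \eqref{add}.
Hence, for any $x\in(0,1)$,
$$
\sum_{n'>n}|s_{n'}-s_{n'-1}|\lesssim|a_n|^{-2+x}\sum_{n'>n}n'^{\,8}|a_{n'}|^{-x}\le C_x|a_n|^{-2+x}.
$$
In case (b) we sum over the intervals $D_j\cap(n,\infty)$. In both cases $s_n$ has a limit $s_\infty$, with $|s_\infty|=1$ and
$$
\tfrac12|a_n|^{-2}\le1-|s_n|\le|s_n-s_\infty|\le|a_n|^{-2+o(1)}.
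$$
Now $p_n=a_n(p_0+s_nq_0)$. The real solution with $p_0=-s_\infty q_0$ has $|p_n|=|a_n|^{-1+o(1)}$, and
any solution with $p_0\ne-s_\infty q_0$ has $|p_n|\asymp|a_n|$ for large $n$.
\end{pf}

\section{Proof of Theorem \ref{main}}\label{s3}

By Appendix \ref{sums} it is enough to work under (H1)--(H3). We first compute the transfer matrix of one block,
then multiply the blocks, and finally pass to the solutions. Measures of sets and the norms $\|\cdot\|_p$ refer to
$\Omega\times K$. The index $j$ is large, $N=2^j$ and $\e=N^{-\alpha}$. An interval is called {\it dyadic}
if it is obtained from $D_j$ by repeated halving.

\subsection{{\sl The local transfer matrix of a block}}

\begin{proposition}\label{block}
There is $\delta_0>0$ such that the following holds for every dyadic $I\subset D_j$ whose mass $\delta=m(I)$ lies in
$[N^{-\nu/2},\delta_0]$:
\begin{equation}\label{LZ}
\big\|\log|a_I|^2-\tau^2|S_I|^2\big\|_1\lesssim\delta^{\frac54}.
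\end{equation}
Moreover, outside a set of measure $\Ord(\delta^{\frac32})$, we have $\|T_B\|\lesssim1$ for all intervals $B\subset I$.
\end{proposition}

The main term in \eqref{LZ} has size $\delta$. It plays the role of the prefactor $\pi C_n(h)\frac{\e^2}h$ of \cite{WZ}.

\medskip
\begin{pf}{Proposition \ref{block}}
Let $B\subset I$ be an interval of mass $m$. By Parseval's identity and (H1)--(H3),
\begin{equation}\label{mom}
\begin{gathered}
\sup_\Omega\int_K|S_B|^2dk\lesssim m,\qquad \E P_B^2\lesssim m,\\
\|S_B\|_4^4+\|A_B\|_2^2+\|M_B\|_2^2\lesssim m(m+N^{-\nu}).
\end{gathered}
\end{equation}
For $M_B$ we used that its coefficient of $z^{2n}$ is $V(n)$ times the difference of the sums of $V$
over the parts of $B$ to the right and to the left of $n$.

Write $|I|=2^{l_0}$. A dyadic $B\subset I$ has {\it level} $l$ if $|B|=2^{-l}|I|$. Put $\vartheta=2^{-\nu/16}$.
Since $2^l\le N$ and $N^{-\nu/2}\le\delta$, at level $l$ we have $m=2^{-l}\delta$ and $m+N^{-\nu}\le2\delta\vartheta^{8l}$.
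For $l<l_0$ let $\mathsf p_B$, $\mathsf s_B$ and $\mathsf y_B$ be the sums over the two halves of $B$ of
$|P|$, $|S|$ and $|A|+|M|$ respectively, and put
\begin{align*}
G_B&=\mathsf p_B^2\mathsf s_B+\mathsf p_B\mathsf s_B^2+(\mathsf p_B+\mathsf s_B)\mathsf y_B+\mathsf y_B^2.
\end{align*}
We apply \eqref{mom} and the Cauchy-Schwarz inequality. In the first two terms of $G_B$ we integrate first in $k$,
on which $\mathsf p_B$ does not depend. This gives
$$
\sum_{{\rm level}\ l}\|G_B\|_1\lesssim\delta^{\frac32}\vartheta^{4l},\qquad
\sum_{{\rm level}\ l}\big(\|\mathsf s_B\|_4^4+\|\mathsf y_B\|_2^2\big)\lesssim\delta^2\vartheta^{8l}.
$$
Let $c_0>0$ be a small constant and $\delta\le\kappa\le1$. By Markov's inequality, outside a set of measure
$\Ord(\delta^{\frac32}/\kappa)$ we have, for all $l<l_0$,
\begin{equation}\label{good}
\max_{{\rm level}\ l}(\mathsf s_B+\mathsf y_B)\le c_0\vartheta^l,\qquad\sum_{{\rm level}\ l}G_B\le\kappa\vartheta^l .
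\end{equation}

Consider the remainders
\begin{equation}\label{rem}
R_B=\big|e^{i\tau P_B}a_B-1-\tau^2A_B\big|+\big|b_B-i\tau S_B-\tau^2M_B\big|,
\end{equation}
and let $\Sigma_l$ be their sum over the level $l$. Under \eqref{good}, Lemma \ref{alg} gives
$$
\Sigma_{l_0}\le C\e^3|I|\le C\kappa\vartheta^{l_0},\qquad
\Sigma_l\le\Sigma_{l+1}\big(1+C(c_0+\Sigma_{l+1})\big)+C\kappa\vartheta^l,
$$
where $C$ is independent of $c_0$ and we used $\e^3|I|=\delta^{3/2}2^{-l_0/2}$.
Choose $c_0$ so that $\vartheta':=\vartheta(1+2Cc_0)<1$, and put $C_1=C/(1-\vartheta')$ and $\delta_0=c_0/C_1$.
For $\kappa\le\delta_0$, downward induction on $l$ gives
\begin{equation}\label{ind}
\Sigma_l\le C_1\kappa\vartheta^l\qquad(0\le l\le l_0).
\end{equation}

Take first $\kappa=\delta_0$. By \eqref{good} and \eqref{ind}, $\|T_B\|\le1+2|b_B|\le1+C\vartheta^l$ for $B$ of level $l\ge1$.
Any subinterval of $I$ is a disjoint union of at most two dyadic intervals of each level $l\ge1$
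(the case $l_0=0$ is trivial). This proves the last assertion.

Take now $\kappa=\delta$, and remove also the set where $|M_I|>\delta^{3/4}$. Outside a set $\mathcal E$ of measure
$\Ord(\delta^{1/2})$ we get
$$
b_I=i\tau S_I+\Ord(\delta^{\frac34}).
$$
Put $L=\log|a_I|^2=\log(1+|b_I|^2)$ and $Q=\tau^2|S_I|^2$. Outside $\mathcal E$ we have
$Q-L\le C\delta^{3/4}|S_I|+Q^2$, and on $\mathcal E$ we have $Q-L\le Q$. Since $\|Q\|_2\lesssim\delta$ by \eqref{mom},
$$
\|(Q-L)_+\|_1\lesssim\delta^{\frac54}+\delta^2+\delta\,|\mathcal E|^{\frac12}\lesssim\delta^{\frac54}.
$$
The same bound holds on $K'$. Finally $|L-Q|=(L-Q)+2(Q-L)_+$. We integrate this identity against a fixed smooth $g\ge1_K$
supported in $K'$. By Lemma \ref{trace} the first term contributes $\Ord(\e\delta)$, and $\e\le\delta^{1/2}$.
\end{pf}

\subsection{{\sl Product over the blocks}}

Divide $D_j$ into equal dyadic {\it blocks} of mass $\delta_j\in(\frac12j^{-1/20},j^{-1/20}]$.
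If $\alpha<\frac12$, divide it also into equal dyadic {\it superblocks} of mass in $(\frac12j^2,j^2]$.
For a block $I=(n_0,n_1]$ we define an interval $I^-$ as follows. If $\alpha=\frac12$, it is $(0,n_0]$.
If $\alpha<\frac12$, it is the part of the superblock containing $I$ that lies to the left of $I$.
In both cases $|I^-|+|I|\lesssim j^22^{2\alpha j}$. Put
$$
\Lambda_j=\sum_{{\rm blocks}\ I\subset D_j}\big(\log|a_{I^-\cup I}|-\log|a_{I^-}|\big),\quad
m_j=2^{(1-2\alpha)j},\quad c_\alpha=\int_1^2\frac{dx}{x^{2\alpha}}.
$$
There are $m_j/\delta_j$ blocks, and the sum telescopes:
\begin{equation}\label{tele}
\Lambda_j=\log\frac{|a_{2N}|}{|a_N|}\quad(\alpha=\tfrac12),\qquad
\Lambda_j=\sum_{{\rm superblocks}\ B}\log|a_B|\quad(\alpha<\tfrac12).
\end{equation}
Sums over $j$ start from a fixed large index.

\begin{proposition}\label{prod}
Almost everywhere on $\Omega\times K$,
$$
\sum_{j\le J}\frac{\Lambda_j}{m_j}=c_\alpha\gamma J+\Ord(J^{0.99}).
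$$
\end{proposition}

\begin{pf}{Proposition \ref{prod}}
Put $F_I=r_{I^-}s_I-\frac12(r_{I^-}s_I)^2$, and let $L,Q$ be as above. For real $k$,
$$
\big|\log|1+r_{I^-}s_I|-\re F_I\big|\le\sum_{n\ge3}\frac{|s_I|^n}n\le|s_I|L\le\min(L,L^{\frac32})\le Q^{\frac32}+\tfrac32|L-Q|,
$$
because $|s_I|^2=1-e^{-L}$. Note that $\gamma=\frac12\tau^2\sigma^2$. By \eqref{comp}, \eqref{LZ} and \eqref{mom},
\begin{equation}\label{split}
\frac{\Lambda_j}{m_j}=c_\alpha\gamma+\frac{\tau^2}2\xi_j+\xi_j'+\xi_j'',\qquad\|\xi_j''\|_1\lesssim\delta_j^{\frac14}\le j^{-\frac1{80}},
\end{equation}
where
$$
\xi_j=\frac1{m_j}\sum_I\sum_{|t|<|I|}C_I(|t|)e^{2ikt},\qquad \xi'_j=\frac1{m_j}\sum_I\re F_I .
$$
These are the interference terms inside the blocks and between the blocks.
Since $\sum_jj^{-0.99}\|\xi_j''\|_1<\infty$, we have $\sum_{j\le J}|\xi''_j|=\Ord(J^{0.99})$ almost everywhere.
It remains to check the hypotheses of Lemma \ref{lln} for $(\xi_j)$ and $(\xi_j')$. Let $j'\le j-\sqrt j$.

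We consider $\xi_j$ in $L^2(\Omega\times(0,\pi))$, where its norm is $\Ord(1)$ by (H3).
The function $\xi_{j'}$ contains only frequencies $|t|\le2^{2\alpha j'}$. By (H3) again, the projection of $\xi_j$ onto
these frequencies has norm
$$
\lesssim\delta_j^{-\frac12}\big(2^{-2\alpha\sqrt j}+2^{-\nu j}\big)^{\frac12}\lesssim j^{-1}.
$$
Hence $|\langle\xi_{j'},\xi_j\rangle|\lesssim j^{-1}$.

For $\xi_j'$ we fix a point of $\Omega$; all bounds are uniform in it. Clearly $|\xi'_j|\lesssim\delta_j^{-1}\lesssim j^{1/20}$.
By Lemma \ref{refl}, $\re F_I$ is a bounded rational function on the unit circle of degree $\Ord(j^22^{2\alpha j})$.
It therefore has $\Ord(j^22^{2\alpha j})$ intervals of monotonicity, and the total variation of $\xi_{j}'$ on $K$ is
$\Ord(j^32^{2\alpha j})$.

Let $I\subset D_j$ be a block and $\eta=j^{10}2^{-2\alpha j}$. Since $F_I$ is bounded on $\mathcal R$, Cauchy's theorem shows that
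$F_I(k)-F_I(k+i\eta)$ has a primitive of size $\Ord(\eta)$ on $K$. Integrating by parts, we get
\begin{equation}\label{shift}
\int_K\xi'_{j'}(k)F_I(k)\,dk=\int_K\xi'_{j'}(k)F_I(k+i\eta)\,dk+\Ord\big(j^{13}2^{-2\alpha\sqrt j}\big).
\end{equation}
Let $I_1$ be the initial segment of $I$ of length $\lceil j^2/\eta\rceil$. Its mass is $\Ord(j^{-8})$. By \eqref{loc},
$$
|F_I(k+i\eta)|\lesssim|s_{I_1}(k+i\eta)|+2^{3j}e^{-cj^2}.
$$
The function $|s_{I_1}|^2$ is bounded and subharmonic in the rectangle over $K'$. Seen from $k+i\eta$ with $k\in K$,
the harmonic measure on the lower side is dominated by the Poisson kernel of the half-plane,
and the other three sides have harmonic measure $\Ord(\eta)$. With \eqref{sL2} this gives
$$
\int_K|s_{I_1}(k+i\eta)|^2dk\lesssim\int_{K'}|s_{I_1}(k)|^2dk+\eta\lesssim j^{-8}.
$$
So \eqref{shift} is $\Ord(j^{-3})$, and $|\langle\xi'_{j'},\xi'_j\rangle|\lesssim\delta_j^{-1}j^{-3}\lesssim j^{-1}$.
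Lemma \ref{lln} and \eqref{split} finish the proof.
\end{pf}

\subsection{{\sl Growth of the solutions}}

All statements in this subsection hold almost everywhere on $\Omega\times K$.
By Proposition \ref{prod}, $\Lambda_j/m_j=\Ord(j^{0.99})$.

\smallskip\noindent
{\it The case $\alpha<\frac12$.} Put $y_j=m_j^{-1}\log|a_{2^j}|\ge0$. There are at most $2m_j/j^2$ superblocks in $D_j$.
Attaching them one at a time by \eqref{add}, and using \eqref{tele}, we get
$$
2^{1-2\alpha}y_{j+1}-y_j=\frac{\Lambda_j}{m_j}+\Ord(j^{-1}).
$$
As $2^{1-2\alpha}>1$, this gives $y_j=\Ord(j^{0.99})$. Summing over $j$ and using
$c_\alpha=(2^{1-2\alpha}-1)/(1-2\alpha)$, we obtain
\begin{equation}\label{ces}
\sum_{j\le J}y_j=\frac{\gamma J}{1-2\alpha}+\Ord(J^{0.99}).
\end{equation}
Hence, for a suitable $C$ and all large $J$, some $j\in[J-CJ^{0.99},J]$ has $y_j\ge\gamma/2$. For $n\in D_J$, \eqref{add} gives
$$
m_jy_j-4\log n\le\log|a_n|\le m_{J+1}y_{J+1}+4\log(2n).
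$$
Thus $\log|a_n|=n^{1-2\alpha+o(1)}$. Lemma \ref{decay}(a) provides a solution with
$-\log U(n)=(1+o(1))\log|a_n|$, and \eqref{rate} follows from \eqref{ces}.

\smallskip\noindent
{\it The case $\alpha=\frac12$.} Here $m_j=1$ and $c_\alpha=\log2$, so \eqref{tele} and Proposition \ref{prod} give
$\log|a_{2^J}|=\gamma\log2^J+\Ord(J^{0.99})$. To treat the other sites, divide $D_j$ into $\Ord(j^4)$ equal dyadic intervals
of mass $\asymp j^{-4}$. Outside a set of measure $\Ord(j^{-2})$ two things hold.
First, by Proposition \ref{block}, the transfer matrices inside each of these intervals are bounded.
Second, by Lemma \ref{nocancel} with $x=j^{-6}$, each of their endpoints $n$ satisfies
$$
\log|a_{(N,n]}|\le\log|a_{D_j}|+6\log j\le\Lambda_j+12\log j .
$$
By the Borel-Cantelli lemma, $\max_{I\subset D_j}\log\|T_I\|=\Ord(j^{0.99})$. Therefore $|a_n|=n^{\gamma+o(1)}$,
and Lemma \ref{decay}(b) provides a solution with $U(n)=n^{-\gamma+o(1)}$.

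\smallskip
We let $K$ exhaust $(0,\pi)$ and apply Fubini's theorem. Almost surely, these asymptotics hold for almost every $E\in(-2,2)$.
Since $\gamma(E)<\frac12$ exactly when $E^2<4-\sigma^2$, the spectral assertions follow from Lemma \ref{spec}.
This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{adia}}\label{s4}

Now $\alpha<\frac12$ and $\e^2\ge h$, where $\e=N^{-\alpha}$ and $h=N^{\beta-2}$.
A crossing is no longer a small perturbation, and Proposition \ref{block} is replaced by an upper bound
$\Ord(1+\mu)$ for each crossing. We take $K$ and $K'$ not containing $\frac\pi2$.

\begin{lemma}\label{cell}
For large $j$, $\log\|T_{D_j}\|\lesssim m_j$ uniformly on $K'$.
\end{lemma}

\begin{pf}{Lemma \ref{cell}}
The norm is the maximum of $|p_{2N}/p_N|$ over real solutions, for which $|\zeta_n|=1$.
Put $\lambda_n=\lambda n^{-\alpha}$. By \eqref{ric},
$$
\log\Big|\frac{p_{2N}}{p_N}\Big|=-\frac\tau2\sum_\pm\im\sum_{n\in D_j}\lambda_ne^{\pm i\varphi(n)}\zeta_n+\Ord(N\e^2).
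$$
We treat the sign $+$; the other one is obtained by changing $\varphi$ to $-\varphi$. Put
$$
x_n=e^{i\varphi(n)}\zeta_n,\qquad\Delta_n=\varphi(n+1)-\varphi(n)+2k,\qquad d_n={\rm dist}(\Delta_n,2\pi\Z).
$$
The sequence $\Delta_n$ is monotone with steps of size $\asymp h$. According to the nearest point of $2\pi\Z$,
it divides $D_j$ into $\Ord(Nh)$ cells of length $\Ord(1/h)$. We show that each cell contributes $\Ord(1+\e^2/h)$,
which suffices since $N\e^2=m_j$.

The $\Ord(\e/h)$ sites of a cell with $d_n<\e$ contribute $\Ord(\e^2/h)$. At the other sites, \eqref{ric} gives
$$
\lambda_nx_n=\frac{\lambda_n(x_{n+1}-x_n)}{e^{i\Delta_n}-1}
+\frac\tau4\lambda_n^2\cot\frac{\Delta_n}2\,\big(1+e^{2i\varphi(n)}\big)(1-\zeta_n)^2+\Ord(\e^2).
$$
These sites form at most two intervals, on which $\lambda_n/(e^{i\Delta_n}-1)$ has supremum and variation $\Ord(1)$.
So the first term sums to $\Ord(1)$. Fix a small $d_*>0$. The second term is $\Ord(\e^2)$ where $d_n>d_*$.

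Where $\e\le d_n\le d_*$, we expand the second term in the monomials $X_n=e^{il\varphi(n)}\zeta_n^{l'}$ with $l\in\{0,2\}$ and
$l'\in\{0,1,2\}$. The term with $l=l'=0$ is real and does not contribute. For the others,
$$
X_{n+1}=e^{i\Theta_n}X_n+\Ord(\e),\qquad\Theta_n=l\Delta_n+2(l'-l)k.
$$
Since $2k$ and $4k$ stay away from $2\pi\Z$, we have $|e^{i\Theta_n}-1|\gtrsim d_n$ if $d_*$ is small. We substitute
$X_n=(X_{n+1}-X_n)/(e^{i\Theta_n}-1)+\Ord(\e/d_n)$. The coefficient $\lambda_n^2\cot(\Delta_n/2)/(e^{i\Theta_n}-1)$
is $\Ord(\e^2d_n^{-2})$, and its derivative with respect to $\Delta_n$ is $\Ord(\e^2d_n^{-3})$.
Its supremum and variation are thus $\Ord(1)$, and summation by parts gives $\Ord(1)$.
The errors add up to $\sum_{d_n\ge\e}\Ord(\e^3d_n^{-2})=\Ord(\e^2/h)$.
\end{pf}

Put $\sigma^2=\frac{\lambda^2}2$ and $Y_j=m_j^{-1}\log|a_{D_j}|-c_\alpha\gamma$. By Lemma \ref{cell}, $Y_j$ is bounded on $K'$.
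Its variation is $\Ord(2^j)$, because $|a_{D_j}|^2$ is rational in $z$ of degree $\Ord(2^j)$.

Van der Corput's inequality bounds a sum of $e^{if(n)}$ over at most $N$ consecutive integers by $C(Nb^{1/2}+b^{-1/2})$
when $|f''|\asymp b$. We apply it to $f(n)=\varphi(n+t)+\varphi(n)$ with $b=N^{\beta-2}$, and for $t\ge1$ to
$f(n)=\varphi(n+t)-\varphi(n)$ with $b=tN^{\beta-3}$. After partial summation,
$$
|C_{D_j}(t)|\lesssim\e^2\big(N^{\frac\beta2}+N^{\frac{3-\beta}2}\big)\qquad\text{for all }t\ge0.
$$
Together with Lemma \ref{trace}, this gives $c>0$ such that $|\int gY_j\,dk|\lesssim2^{-cj}\|g\|_{C^3}$
for $g$ supported in $K'$. Let $g$ be the mollification of $1_KY_{j'}$ at the scale $x=2^{-cj/4}$. Then
$$
\Big|\int_KY_{j'}Y_j\,dk\Big|\lesssim x2^{j'}+x^{-3}2^{-cj}\lesssim2^{-cj/8}\qquad\text{for }j'\le cj/8 .
$$
So Lemma \ref{lln} applies to the sequence $(Y_{2^l})_l$, and $\sum_{l\le L}Y_{2^l}=\Ord(L^{0.99})$ for almost every $k$.

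For such $k$ and all large $L$, some $l\in[\frac34L,L]$ has $Y_{2^l}\ge-\frac12c_\alpha\gamma$.
Given a large $n$, take the largest $L$ with $D_{2^L}\subset(0,n]$ and put $j=2^l$.
Then $j\ge\sqrt{\log n}$, and two applications of \eqref{add} give
$$
\log|a_n|\ge\log|a_{D_j}|-8\log n\ge\tfrac12c_\alpha\gamma\,2^{(1-2\alpha)\sqrt{\log n}}-8\log n .
$$
Thus $\log|a_n|/\log n\to\infty$. Theorem \ref{adia} follows from Lemmas \ref{decay}(a) and \ref{spec}.

\appendix

\section{{\sl From solutions to spectral measures}}

The argument of this appendix is standard; see \cite{KLS}. Put $\|u\|_L^2=\sum_{n=1}^Lu(n)^2$.
A non-zero solution $u$ is {\it subordinate} if $\|u\|_L/\|\tilde u\|_L\to0$ for every solution $\tilde u$ independent of $u$.
Let $u_\theta$ be the solution with $u_\theta(0)=\theta$, $u_\theta(1)=1$, and let $\tilde u$ be the one with
$\tilde u(0)=1$, $\tilde u(1)=0$. We quote three facts.
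\begin{enumerate}
\item[(S1)] The absolutely continuous part of $\rho_\theta$ gives no mass to the set of $E$ admitting a subordinate solution.
The singular part is carried by the set of $E$ at which $u_\theta$ is subordinate \cite{KP}.
\item[(S2)] $\int_\R\rho_\theta(X)\,d\theta$ is the Lebesgue measure of $X$, for every Borel set $X$ \cite[Chapter 11]{Si05}.
\item[(S3)] For $0<d<1$, $\limsup_{x\to0^+}x^{-d}\rho_\theta((E-x,E+x))=\infty$ if and only if
$\liminf_{L\to\infty}\|u_\theta\|_L/\|\tilde u\|_L^{d/(2-d)}=0$ \cite{JL}.
\end{enumerate}

\begin{lemma}\label{spec}
Suppose that Lemma \ref{decay} applies for all $E$ in a Borel set $X$ of full measure in $(-2,2)$, and that $V(n)\to0$.
Then every $\rho_\theta$ is singular. For almost every $\theta$, all eigenvalues in $(-2,2)$ lie in $X$, and:
\begin{itemize}
\item $\rho_\theta$ is pure point where {\rm(a)} holds, and where {\rm(b)} holds with $\gamma>\frac12$;
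\item $\rho_\theta$ is continuous where {\rm(b)} holds with $\gamma<\frac12$, and its lower local dimension there is
$1-2\gamma$, $\rho_\theta$-almost everywhere.
\end{itemize}
\end{lemma}

\begin{pf}{Lemma \ref{spec}}
The spectrum outside $[-2,2]$ is discrete. For $E\in X$ the decaying solution of Lemma \ref{decay} is subordinate,
so $\rho_\theta$ is singular by (S1). By (S2), $\rho_\theta((-2,2)\setminus X)=0$ for almost every $\theta$.
For such $\theta$ and $\rho_\theta$-almost every $E\in(-2,2)$, (S1) shows that $u_\theta$ is a multiple of the decaying solution.
If this solution is in $\ell^2$, then $E$ is one of the countably many eigenvalues.
If $\gamma<\frac12$, then $E$ is not an eigenvalue, $\|u_\theta\|_L=L^{\frac12-\gamma+o(1)}$ and
$\|\tilde u\|_L=L^{\frac12+\gamma+o(1)}$. The condition in (S3) then holds for $d>1-2\gamma$ and fails for $d<1-2\gamma$.
\end{pf}

\section{{\sl Exponential sums}}\label{sums}

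We check (H1)--(H3) for \eqref{pot} with $\sigma^2=\frac{\lambda^2}2$. Property (H1) is clear.
For $t\ge1$,
\begin{equation}\label{corr}
C_I(t)=\sigma^2\sum_\pm\ \sum_{n,\,n+t\in I}\frac{\cos\big(2\pi\omega((n+t)^\beta\pm n^\beta)\big)}{n^\alpha(n+t)^\alpha},
\end{equation}
and $C_I(0)$ is the term with the sign $+$ and $t=0$. As $C_I(t)=0$ for $t\ge|I|$, we may assume $\ell\le|I|$ in (H3).

\subsection{Almost every frequency}

Let $\Omega$ be any interval of length one, with Lebesgue measure. For real $x_n$,
\begin{equation}\label{mv}
\int_\Omega\Big|\sum_nc_ne^{2\pi i\omega x_n}\Big|^2d\omega\lesssim\sum_{|x_n-x_{n'}|\le1}|c_n||c_{n'}|.
\end{equation}
Indeed, $1_\Omega$ is majorized by a multiple of a translate of $(\frac{\sin\pi\omega}{\pi\omega})^2$,
whose Fourier transform is bounded and supported in $[-1,1]$.
The sequences $n^\beta$ and $(n+t)^\beta+n^\beta$ increase by steps at least $1$.
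The sequence $(n+t)^\beta-n^\beta$ increases by steps $\gtrsim tN^{\beta-2}$. Hence \eqref{mv} gives (H2),
the bound $\E\,C_I(0)^2\lesssim N^{-4\alpha}|I|$, and
$$
\E\,C_I(t)^2\lesssim N^{-4\alpha}|I|\Big(1+\frac{N^{2-\beta}}t\Big)\qquad(t\ge1).
$$
Summing over $t$, we find
$$
\E\sum_{0\le t\le\ell}C_I(t)^2\lesssim m(I)\big(\ell N^{-2\alpha}+\mu\log2N\big),\qquad\mu=N^{2-\beta-2\alpha}.
$$
This is (H3) for any $\nu\in(0,1]$ with $\nu<2\alpha+\beta-2$. It is the only place where the non-adiabatic condition is used.

\subsection{Quadratic phases}

Let $\beta=2$, let $\omega$ have bounded partial quotients, and take $\Omega=\{\omega\}$. Hardy and Littlewood \cite{HL} proved that
$|\sum_{n=1}^Le^{2\pi i(\omega n^2+yn)}|\le C_\omega\sqrt L$ uniformly in $y$. By translation this holds on every interval of length $L$,
and it also holds for $2\omega$. Partial summation gives (H2) and bounds the term with the sign $+$ in \eqref{corr} by
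$CN^{-2\alpha}|I|^{1/2}$. The term with the sign $-$ is at most $CN^{-2\alpha}/{\rm dist}(2\omega t,\Z)$.
The points $2\omega t$, $0\le t\le\ell$, are $c/\ell$-separated modulo $1$, so
$$
\sum_{1\le t\le\ell}{\rm dist}(2\omega t,\Z)^{-2}\lesssim\ell^2\le\ell|I|.
$$
This proves (H3).

\section{{\sl A law of large numbers}}

\begin{lemma}\label{lln}
Let $\xi_j$ be square integrable functions on a finite measure space. If $\|\xi_j\|_2\lesssim j^{1/20}$, and
$|\langle\xi_{j'},\xi_j\rangle|\lesssim j^{-1}$ for $j'\le j-\sqrt j$, then $\sum_{j\le J}\xi_j=\Ord(J^{0.99})$ almost everywhere.
\end{lemma}

\begin{pf}{Lemma \ref{lln}}
Expanding the square gives $\|\sum_{j\le J}\xi_j\|_2^2\lesssim J^{1.6}$. Hence
$$
\Big\|\sum_{j\le n^3}\xi_j\Big\|_2^2\lesssim n^{4.8},\qquad\Big\|\sum_{n^3<j\le(n+1)^3}|\xi_j|\Big\|_2^2\lesssim n^{4.3}.
$$
The set where one of these two sums exceeds $n^{2.97}$ in modulus has measure $\Ord(n^{-1.14})$,
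and the Borel-Cantelli lemma applies.
\end{pf}

\section{{\sl Algebra of the remainders}}

We keep the notation $\mathsf p=\mathsf p_B$, $\mathsf s=\mathsf s_B$, $\mathsf y=\mathsf y_B$, $G_B$ and $R_B$
from the proof of Proposition \ref{block}. The diagonal phase $e^{i\tau P_B}$ is not expanded in \eqref{rem}.
For this reason $\mathsf p$ is absent from the factor multiplying $\mathsf r$ below, and the second moment (H2) is enough.

\begin{lemma}\label{alg}
Let $k\in K$. Then $R_{\{n\}}\lesssim|V(n)|^3$. If $B$ has left half $B'$ and right half $B''$, and
$\mathsf r=R_{B'}+R_{B''}$, then
$$
R_B\le\mathsf r\big(1+C(\mathsf s+\mathsf y+\mathsf r)\big)+CG_B .
$$
\end{lemma}

\begin{pf}{Lemma \ref{alg}}
For one site, $b=i\tau S$, $M=0$ and $R=|e^{ix}(1-ix)-1-\frac{x^2}2|\le\frac13|x|^3$ with $x=\tau V(n)$.

For the second claim we mark the quantities of the two halves by primes and write
$$
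a=e^{-i\tau P}(1+X),\qquad X=\tau^2A+f_1,\qquad b=i\tau S+\tau^2M+f_2,
$$
so that $R=|f_1|+|f_2|$. On each half, $X=\Ord(\mathsf y+\mathsf r)$ and $b=i\tau S+\Ord(\mathsf y+\mathsf r)$.
The sums $P$ and $S$ are additive, while
$$
A=A'+A''+S''\overline{S'},\qquad M=M'+M''+P''S'-P'S''.
$$
Put $Z=(\mathsf y+\mathsf r)(\mathsf s+\mathsf y+\mathsf r)$. From $a=a''a'+b''\overline{b'}$ we get
$$
X=X'+X''+X'X''+e^{i\tau P}b''\overline{b'}=X'+X''+\tau^2S''\overline{S'}+\Ord(Z+\mathsf p\mathsf s^2).
$$
Hence $|f_1|\le|f_1'|+|f_1''|+C(Z+\mathsf p\mathsf s^2)$. From $b=a''b'+b''\overline{a'}$ we get
$$
b=e^{-i\tau P''}b'+e^{i\tau P'}b''+\Ord(Z).
$$
We expand the two exponentials to first order where they multiply $S'$ and $S''$, and to order zero where they multiply
$M'$ and $M''$. In front of $f_2'$ and $f_2''$ we use only that they have modulus one. This gives
$$
|f_2|\le|f_2'|+|f_2''|+C(Z+\mathsf p^2\mathsf s+\mathsf p\mathsf y).
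$$
Adding the two bounds and using $Z\le\mathsf y(\mathsf s+\mathsf y)+2\mathsf r(\mathsf s+\mathsf y+\mathsf r)$ proves the lemma.
\end{pf}

\end{document}
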